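\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sub}{\subseteq}

\title{On the Erd\H{o}s--Purdy problem on similar copies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}
\maketitle

\begin{abstract}
We prove that for every finite $Q\subset\R^2$ the maximum number of similar copies of $Q$ among $n$ points in the plane is $(c_Q+o(1))n^2$ for some constant $c_Q$. For the isosceles right triangle we show that $c_Q=0.43306\ldots$, so a construction of \'Abrego, Fern\'andez-Merchant and Roberts is asymptotically optimal.
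\end{abstract}

\section{Introduction}

Counting the occurrences of a given shape in a finite point set is one of the basic tasks of Combinatorial Geometry (see the book by Brass, Moser and Pach \cite{BMP}). For a finite set $Q\subset\R^2$ with $|Q|\ge3$, let $S_Q(n)$ be the largest number of subsets similar to $Q$ in a set of $n$ points in the plane. The problem of estimating $S_Q(n)$ goes back to Erd\H{o}s and Purdy \cite{EP} in the 1970s. The images of two points determine a similarity up to reflection, so $S_Q(n)=O(n^2)$. Elekes and Erd\H{o}s \cite{EE} showed that this order is attained by all triangles and all sets with algebraic coordinates. Laczkovich and Ruzsa \cite{LR} showed that it is attained exactly when all cross-ratios of $Q\subset\C$ are algebraic.

The coefficient of $n^2$ is a harder matter. \'Abrego and Fern\'andez-Merchant \cite{AF} gave bounds for equilateral triangles, and Kurz \cite{Ku} did so for squares. For isosceles right triangles, \'Abrego, Fern\'andez-Merchant and Roberts \cite{AFR} obtained the lower bound $0.43306\ldots$ and the upper bound $2/3$. \'Abrego, Elekes and Fern\'andez-Merchant \cite{AEF} showed that sets with many copies contain large lattice-like pieces. Apart from some collinear examples such as arithmetic progressions \cite{AFKK}, this work leaves open whether there is a coefficient to be determined at all, as is pointed out in \cite{AFR,Ku}. There is no evident way to turn a good configuration of one size into a good configuration of another, since disjoint unions and products both lose a constant factor.

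\begin{prob}
Does $S_Q(n)/n^2$ converge for every $Q$? What is its limit for the isosceles right triangle?
\end{prob}

We answer both questions.

\begin{thm}\label{limit}
For every finite $Q\subset\R^2$ with $|Q|\ge3$ the limit $c_Q=\lim_{n\to\infty}S_Q(n)/n^2$ exists.
\end{thm}

For $0\le t\le2$ put
\begin{equation}\label{psi}
\psi(t)=t-\frac1\pi\Big(\big(t-\tfrac12\big)\arccos(1-t)+\tfrac12(1+t)\sqrt{t(2-t)}\Big),
\qquad \gamma_0=\psi(1)=\frac34-\frac1\pi .
\end{equation}

\begin{thm}\label{irt}
The maximum number of isosceles right triangles spanned by $n$ points in the plane is $(\gamma+o(1))n^2$, where
\[ \gamma=\max_{0\le t\le 1/4}\frac{\gamma_0(1+t^2)+\psi(t)+t^2/2}{(1+t)^2}=0.43306\ldots. \]
\end{thm}

The lower bound in Theorem \ref{irt} is the construction from \cite{AFR}. Colour $\Z^2$ like a chessboard, and take the black points in a large disc together with the white points in a concentric disc of $t$ times the area. The best choice is $t\approx0.0356$. The more obvious candidate, consisting of all lattice points in one disc, gives only $\gamma_0=0.43169\ldots$.

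\subsection{Patterns and rescaling}

Theorem \ref{limit} is a consequence of a statement about linear equations. A \emph{pattern} is a tuple $p=(p_1,\dots,p_m)$ of $m\ge2$ distinct complex numbers with $p_1=0$ and $p_2=1$. A \emph{$p$-tuple}, in a vector space over a field containing the $p_j$, is a tuple of the form $(u+p_1v,\dots,u+p_mv)$. It is determined by any two of its entries. Let $T_p(X_1,\dots,X_m)$ be the number of $p$-tuples in $X_1\times\dots\times X_m$. Put $T_p(X)=T_p(X,\dots,X)$, and $T_\cP(X)=\sum_{p\in\cP}T_p(X)$ for a set $\cP$ of patterns.

\begin{thm}\label{general}
If $\cP$ is a finite set of patterns, each with at least three entries, then $n^{-2}\max\{T_\cP(A):A\subset\C,\ |A|=n\}$ converges as $n\to\infty$.
\end{thm}

To obtain Theorem \ref{limit}, list a similar copy of $Q$ as a pattern $p$ and take $\cP=\{p,\bar p\}$. Every copy of $Q$ contributes the same amount to $T_\cP(A)$, and the constant tuples contribute $O(n)$. Taking $\cP=\{p\}$ gives the same result for orientation-preserving similarities.

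We will be working with sequences of configurations indexed by $n$. To avoid passing repeatedly to subsequences, we use a non-principal ultrafilter on $\mathbb N$. From now on, objects may depend on $n$ unless they are called \emph{fixed}, and assertions about them need only hold for a set of $n$ in the ultrafilter. The symbols $\lim$, $O$, $\Theta$ and $o$ are understood accordingly. In particular, every bounded quantity has a limit, and every positive integer is either fixed or tends to infinity.

Let $K\subset\C$ be a fixed number field, with ring of integers $\cO$ and a fixed integral basis $\omega_1,\dots,\omega_D$. For fixed $k$, the \emph{box} in $\cO^k$ with \emph{sides} $N_1,\dots,N_k\in\mathbb N$ is the set of $(r_1,\dots,r_k)$ such that all coordinates of $r_j$ in this basis lie in $[-N_j,N_j]$. We multiply elements of $\cO^k$ componentwise. The next result allows us to move a configuration in a box to every sufficiently large scale.

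\begin{thm}\label{rescale}
Let $C$ be a box in $\Gamma=\cO^d$ whose sides $N_1,\dots,N_d$ all tend to infinity. Put $e=dD$ and $V=(N_1\cdots N_d)^D$. Suppose we are given a fixed number of tuples $(p;X_1,\dots,X_m)$, where $p\in K^m$ is a fixed pattern and $X_j\sub C$. Then for every fixed $\epsilon>0$ and every sufficiently large fixed integer $M$ there is a random pair $(a,q)\in\Gamma^2$ with the following property. Writing $X^*=\{y\in\Gamma:a+qy\in X\}$, we always have $|C^*|\le(4M)^e$, and for each of the given tuples
\[ \left|\frac{\E|X_j^*|}{M^e}-\frac{|X_j|}{V}\right|\le\epsilon,\qquad
\left|\frac{\E\,T_p(X_1^*,\dots,X_m^*)}{M^{2e}}-\frac{T_p(X_1,\dots,X_m)}{V^2}\right|\le\epsilon .\]
\end{thm}

Convergence theorems for linear configurations in cyclic groups were proved by Croot \cite{Cr} and by Candela and Sisask \cite{CS}. Like \cite{CS}, the proof of Theorem \ref{rescale} uses nilsequences. They are not needed for Theorem \ref{irt}.

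\subsection{Stability}

Our approach is taken from the proof of Ruzsa's discrete Brunn--Minkowski conjecture by van Hintum, Keevash and Tiba \cite{HKT}. They use Freiman's theorem to show that nearly extremal sets are dense in a box of sufficiently high dimension, and then apply a sharp continuous inequality inside the box. For similar copies the appropriate structure consists of several dilates of one box over a number field. A \emph{type} is a tuple $\tau=(p;i_1,\dots,i_m)$, where $p\in\cP$ has $m$ entries and $i_1,\dots,i_m\in\{1,\dots,s\}$.

\begin{thm}\label{stab}
Fix $\cP$ as in Theorem \ref{general}, and let $E$ be the field generated by the entries of its patterns. Fix $\beta>0$, and suppose that $A\subset\C$ has $|A|=n$ and $\lim T_\cP(A)/n^2>\beta$. Then there are a fixed number field $K\sub E$, fixed $\lambda_1,\dots,\lambda_s\in E^\times$, a fixed set $\cT$ of types, a box $C\subset\cO^k$ of size $O(n)$, an $\cO$-linear map $\phi:\cO^k\to\C$ that is injective on $C$, and sets $X_1,\dots,X_s\sub C$ of size $\Theta(n)$, such that the following hold.
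\begin{enumerate}[(i)]
\item The sets $\lambda_i\phi(X_i)$ are disjoint subsets of $A$, and $\lambda_i=\lambda_{i'}$ whenever $\lambda_i/\lambda_{i'}\in K$.
\item For each $\tau=(p;i_1,\dots,i_m)\in\cT$ there is a fixed pattern $p^\tau\in K^m$ such that $x\in\C^m$ is a $p^\tau$-tuple if and only if $(\lambda_{i_1}x_1,\dots,\lambda_{i_m}x_m)$ is a $p$-tuple.
\item $\sum_{\tau\in\cT}T_{p^\tau}(X_{i_1},\dots,X_{i_m})\ge\beta\big(\sum_i|X_i|\big)^2$.
\end{enumerate}
\end{thm}

The first step of its proof is a decomposition in the style of Green and Sisask \cite{GS}. Such decompositions were applied to single equations in three integer variables by Aaronson \cite{Aa} and by Ran\dj elovi\'c, Shao, Xu, Zhang and Zhou \cite{RSXZZ}. The latter authors express the upper limit for such an equation as a supremum of finite optimisation problems.

Theorem \ref{general} follows by combining Theorems \ref{stab} and \ref{rescale}. For Theorem \ref{irt} we will see that $K=\Q(\ii)$, so the box is long in at least two real directions and the planar Riesz--Sobolev inequality becomes available. We apply it at each node of the binary tree of residue classes modulo powers of $1-\ii$, and sum the resulting bounds with a potential function. Splitting into residue classes was used for equations over $\Z$ in \cite{LP,Ko,RSXZZ}.

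\section{Lemmas and tools}

The three parts of this section prepare for Theorems \ref{stab}, \ref{rescale} and \ref{irt} respectively.

\subsection{Coverings}

For $X,Y\subset\C$ of size $\Theta(n)$, write $X\sim Y$ if $|X+Y|=O(n)$. By the Pl\"unnecke--Ruzsa inequalities (see \cite{TV}), this is an equivalence relation on the sets with $X\sim X$. Each equivalence class is closed under translation, negation, sums, unions and taking subsets of size $\Theta(n)$. We write $\kappa X=\{\kappa x:x\in X\}$.

The following are the theorems of Balog--Szemer\'edi--Gowers and Freiman (see \cite{TV}), and of Konyagin and \L aba \cite{KL} (see also \cite{CL1}).

\begin{thm}\label{classical}
Let $X\subset\C$ be finite.
\begin{enumerate}[(a)]
\item If $|X|\le n$ and $x_1+x_2=x_3+x_4$ has at least $cn^3$ solutions in $X$, then some $X'\sub X$ has $|X'|\ge c'n$ and $|X'+X'|\le n/c'$, where $c'>0$ depends only on $c>0$.
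\item If $X\sim X$, then $X$ lies in a set $P=\{\sum_{j\le k}a_jv_j:a_j\in\Z,\ |a_j|\le N_j\}$ with $k=O(1)$ and $|P|=O(n)$.
\item If $\kappa$ is a fixed transcendental number and $|X|\to\infty$, then $|X+\kappa X|/|X|\to\infty$.
\end{enumerate}
\end{thm}

Part (c) is often stated for real numbers. It only concerns finite-dimensional vector spaces over $\Q(\kappa)$, so the complex case is equivalent.

\begin{lem}\label{comm}
Suppose $X\sim X$ and $Y\sim Y$.
\begin{enumerate}[(a)]
\item If $|Z|=O(n)$ and $x+y\in Z$ for $\Theta(n^2)$ pairs $(x,y)\in X\times Y$, then $X\sim Y$.
\item The fixed $\kappa\in\C$ with $|X+\kappa X|=O(n)$ form a field of algebraic numbers.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), some $z\in Z$ has $|X\cap(z-Y)|=\Theta(n)$, and this intersection is equivalent to both $X$ and $Y$. In (b), if $\kappa X\sim X\sim\kappa'X$, then $\kappa^{-1}X\sim X$ and $\kappa\kappa'X\sim\kappa X\sim X$, while $(\kappa-\kappa')X\sub\kappa X-\kappa'X\sim X$. So these numbers form a field, which is algebraic by Theorem \ref{classical}(c).
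\end{proof}

The next lemma is a form of the Freiman theorem over number fields due to Conlon and Lim \cite{CL2}. We include a proof of the version that we use.

\begin{lem}\label{box}
Suppose $B\sim\kappa B$ for every fixed $\kappa\in K^\times$. Then there are a box $C\subset\cO^k$ of size $O(n)$ and an $\cO$-linear map $\phi:\cO^k\to\C$ with $B\sub\phi(C)$. Moreover, for every fixed $t$, the map $\phi$ is injective on the box whose sides are $t$ times those of $C$.
\end{lem}

\begin{proof}
Consider a finitely generated torsion-free $\cO$-module $\Lambda$ of fixed rank $k$, a norm on $\Lambda\otimes\R$ for which each $\omega_l$ has operator norm $O(1)$, and an $\cO$-linear map $\chi:\Lambda\to\C$. Put $\Lambda_t=\{x\in\Lambda:\|x\|\le t\}$. Call these data a \emph{model} if $B\sub\chi(\Lambda_1)$ and $|\chi(\Lambda_1)|=O(n)$. A maximal $1$-separated subset of $\Lambda_t$ has size $O_t(1)$, so in a model $|\chi(\Lambda_t)|=O_t(n)$.

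A model exists. Indeed, take $P\supseteq B$ from Theorem \ref{classical}(b), let $\Lambda=\cO^k$ and $\chi(r)=\sum r_jv_j$, and use the weighted supremum norm for which $\Lambda_1$ is the box with sides $N_j$. As $P\sim B$, we have $\chi(\Lambda_1)=\sum_l\omega_lP\sim B$.

Take a model of least rank. We claim that $\chi$ is injective on $\Lambda_t$ for every fixed $t$. Otherwise $\chi(z)=0$ for some $z\ne0$ with $\|z\|=O(1)$. Then $\chi$ factors through $\Lambda'=\Lambda/(\Lambda\cap Kz)$, which we give the quotient norm. By rounding the coefficients of the vectors $\omega_lz$, we can lift any element of $\Lambda'_1$ to an element of $\Lambda$ of norm at most $1+\sum_l\|\omega_lz\|=O(1)$. So $\Lambda'$ is a model of smaller rank, a contradiction.

For $j=1,\dots,k$ let $b_j$ be a shortest vector of $\Lambda$ outside the $K$-span of $b_1,\dots,b_{j-1}$. The vectors of $\Lambda$ shorter than $b_j$ span a real space of dimension at most $(j-1)D$. So the successive minima of $\Lambda$ with indices $(j-1)D+1,\dots,jD$ are at least $\|b_j\|$. Also $\|\omega_lb_j\|=\Theta(\|b_j\|)$. Let $h$ be the index of $\sum_j\cO b_j$ in $\Lambda$. The cross-polytope with vertices $\pm\omega_lb_j/\|\omega_lb_j\|$ lies in the unit ball, and by Minkowski's second theorem its volume is at least a fixed positive multiple of $h$ times that of the ball. Thus $h=O(1)$.

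Replacing one pair of vertices by $\pm x$, where $\|x\|\le1$, and comparing volumes again, we see that the coefficient of $\omega_lb_j$ in $x$ is $O(1/\|b_j\|)$. So for a large fixed $c$, the box $C$ with sides $\lfloor c/\|b_j\|\rfloor$ satisfies
\[ h\Lambda_1\sub\Big\{\sum r_jb_j:r\in C\Big\}\sub\Lambda_{O(1)} .\]
Discard any coordinates whose side is zero, and put $\phi(r)=h^{-1}\chi(\sum r_jb_j)$. The claim gives the required injectivity, and also $|C|\le|\chi(\Lambda_{O(1)})|=O(n)$.
\end{proof}

\subsection{Residue classes}\label{sec:res}

Let $\Gamma,C,e,V$ be as in Theorem \ref{rescale}. The integral basis identifies $\Gamma$ with $\Z^e$ and the algebra $\Gamma\otimes\R$ with $\R^e$. Writing $N=(N_1,\dots,N_d)\in\Gamma$, we have $C=\{x\in\Gamma:x/N\in[-1,1]^e\}$. A \emph{class} is a fixed coset $R$ of a subgroup of finite index, and $[R]$ denotes this index.

A \emph{nilmanifold} is a quotient $G/\Delta$ of a connected, simply connected nilpotent Lie group by a lattice. Polynomial maps $\rho:\Z^r\to G$ are taken with respect to the lower central series (see \cite{GTZ}). By a \emph{nilsequence} on $\Z^r$ we mean a function $F(\rho(x)\Delta)$, where $G/\Delta$ and the continuous function $F:G/\Delta\to\R$ are fixed, and the polynomial map $\rho$ may depend on $n$. Nilsequences are closed under sums, products, truncation to $[0,1]$ and affine substitutions. We need three facts about them. The first two are due to Green, Tao and Ziegler \cite[Theorem 1.3 and Appendix C]{GTZ}, and the third to Leibman \cite{Le}.

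\begin{thm}\label{nil}\leavevmode
\begin{enumerate}[(a)]
\item For $m\ge2$ and $\kappa>0$ there are $c>0$ and a finite list of nilmanifolds with metrics for which the following holds. If $h:\{1,\dots,L\}\to[-1,1]$ has Gowers $U^m$ norm at least $\kappa$, then $|\E_xh(x)F(b^xz)|\ge c$ for some $G/\Delta$ in the list, $b\in G$, $z\in G/\Delta$ and $c^{-1}$-Lipschitz $F:G/\Delta\to[-1,1]$.
\item The polynomial maps $\Z^r\to G$ with values in $\Delta$ form a cocompact subgroup of the group of all polynomial maps $\Z^r\to G$.
\item For any fixed polynomial map $\rho:\Z^r\to G$ there is a subgroup of finite index in $\Z^r$, on each coset of which $\rho(x)\Delta$ is well distributed with respect to the invariant probability measure on a closed orbit of a connected closed subgroup of $G$.
\end{enumerate}
\end{thm}

For bounded functions on $C$, extended by zero to $\Gamma$, we use the seminorms
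\[ \|h\|_2^2=\lim\E_{x\in C}h(x)^2,\qquad
\|h\|_{U^m}^{2^m}=\lim V^{-m-1}\sum_{x,y_1,\dots,y_m\in\Gamma}\ \prod_{I\sub\{1,\dots,m\}}h\Big(x+\sum_{i\in I}y_i\Big).\]
The following is a standard form of the arithmetic regularity lemma.

\begin{lem}\label{reg}
Let $X\sub C$, and fix $m\ge2$ and $\eta>0$. There is a $[0,1]$-valued nilsequence $h$ on $\Gamma$ such that for every fixed $\kappa>0$ some $[0,1]$-valued nilsequence $h'$ has $\|h-h'\|_2\le2\eta$ and $\|1_X-h'\|_{U^m}\le\kappa$.
\end{lem}

\begin{proof}
There is a homomorphism $\Gamma\to\Z$ that restricts to a Freiman isomorphism from $C$ into an interval of length $O(V)$. So by Theorem \ref{nil}(a), any $g:C\to[-1,1]$ with $\|g\|_{U^m}>\kappa$ has inner product at least $c(\kappa)>0$ with a nilsequence bounded by $1$. Here we may take $F$ to be fixed by the Arzel\`a--Ascoli theorem.

Let $\iota$ be the infimum of $\|1_X-h\|_2^2$ over all nilsequences $h$. Choose $h$ within $\eta^2$ of this infimum, and $h'$ within less than $\min\{\eta^2,c(\kappa)^2\}$ of it. By truncation we may take both to be $[0,1]$-valued. The parallelogram law gives $\|h-h'\|_2\le2\eta$. If $\|1_X-h'\|_{U^m}>\kappa$, then adding to $h'$ a multiple of a correlating nilsequence reduces $\|1_X-h'\|_2^2$ by at least $c(\kappa)^2$, which is impossible.
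\end{proof}

Let $H:\Z^r\to[0,1]$ be fixed. Call $W\in\mathbb N$ a \emph{modulus} for $H$ if the mean of $H$ on $R\cap[1,\ell]^r$ converges as $\ell\to\infty$ for every class $R$, and any two classes in the same coset of $W\Z^r$ give the same limit. This is a Borel condition on $H$, and a multiple of a modulus is a modulus.

\begin{lem}\label{modulus}
All translates of a $[0,1]$-valued nilsequence on $\Z^r$ lie in a fixed compact set $\Omega\sub[0,1]^{\Z^r}$, every element of which has a modulus.
\end{lem}

\begin{proof}
We may assume $0\le F\le1$. Let $\Omega$ consist of the functions $F(\rho(\cdot)\Delta)$ for all polynomial maps $\rho$. This set is translation-invariant, and it is compact by Theorem \ref{nil}(b).

Given $\rho$, consider one of the cosets from Theorem \ref{nil}(c), with its orbit $Y$. Partition it into finitely many smaller classes and apply the theorem to each. This writes the measure on $Y$ as a finite positive combination of the measures on connected orbits $Y'\sub Y$. Each $Y'$ has positive measure in $Y$, so has the same dimension, and therefore $Y'=Y$. Thus $\rho(x)\Delta$ is well distributed in $Y$ along every class inside the coset.
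\end{proof}

We now show that common differences of $p$-tuples are evenly spread among the classes inside any one class of a suitable modulus. It is essential that the error does not depend on the index. Given a fixed pattern $p\in K^m$ and $X_1,\dots,X_m\sub C$, put
\[ f(v)=V^{-1}\,|\{u\in\Gamma:u+p_jv\in X_j\text{ for all }j\}|\qquad(v\in\Gamma).\]
Then $0\le f\le3^e$, and $f$ is supported on $C-C$. For a class $R\sub\Gamma$ and a fixed convex set $U\sub\R^e$, put
\[ \Sigma(R,U)=\lim\frac{[R]}{V}\sum_{v\in R,\ v/N\in U}f(v).\]

\begin{lem}\label{classes}
For every fixed $\eta>0$ there is a fixed $W\in\mathbb N$ such that $|\Sigma(R,U)-\Sigma(R',U)|\le\eta$ for all $U$ and all classes $R,R'$ contained in a common coset of $W\Gamma$.
\end{lem}

\begin{proof}
It is enough to obtain the bound $O(\eta)$. Implied constants in this proof do not depend on $\eta,R,R'$ or $U$. Let $\Gamma_0=\{v\in\Gamma:p_jv\in\Gamma\text{ for all }j\}$, a subgroup of finite index outside which $f$ vanishes. We will have $W\Gamma\sub\Gamma_0$, so only classes inside $\Gamma_0$ matter.

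For $g_1,\dots,g_m:C\to[-1,1]$, define $\Sigma(R,U;g_1,\dots,g_m)$ as above with $V^{-1}\sum_u\prod_jg_j(u+p_jv)$ in place of $f(v)$. For each $j$ we have
\begin{equation}\label{twobounds}
|\Sigma(R,U;g_1,\dots,g_m)|=O\big(\min\{\|g_j\|_2,\ [R]\,\|g_j\|_{U^m}\}\big).
\end{equation}
For the first bound, there are $O(V/[R])$ relevant $v$, and for each of them the sum over $u$ is at most $\sum_x|g_j(x)|$ in absolute value. For the second, choose primes $P_i\in[cN_i,2cN_i]$ with $c$ large and fixed, and reduce to the ring $Z=\prod_i\cO/P_i\cO$. There is no wrap-around, $|Z|=\Theta(V)$, and all differences $p_j-p_{j'}$ with $j\ne j'$ are invertible in $Z$. The generalised von Neumann inequality, obtained by $m$ applications of Cauchy--Schwarz, gives
\[ \Big|\E_{u,v\in Z}\,w(v)\prod_{j'}g_{j'}(u+p_{j'}v)\Big|\le\|g_j\|_{U^m(Z)}\qquad\text{whenever }|w|\le1.\]
We take $w$ to be the indicator of $\{v\in R\cap(C-C):v/N\in U\}$.

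Apply Lemma \ref{reg} to each $X_j$ to obtain $h_j$, and write $1_{X_j}-h_j=(1_{X_j}-h_j')+(h_j'-h_j)$ with $\kappa=\eta/[R]$. By \eqref{twobounds}, for all $R$ and $U$ we have
\begin{equation}\label{replace}
\Sigma(R,U)=\Sigma(R,U;h_11_C,\dots,h_m1_C)+O(\eta).
\end{equation}

Identify $\Lambda=\Gamma\times\Gamma_0$ with $\Z^{2e}$. The function $H(u,v)=\prod_jh_j(u+p_jv)$ is a nilsequence on $\Lambda$. Take $\Omega$ from Lemma \ref{modulus}, and let $\mu$ be the weak limit of the law of $H(x+\cdot)\in\Omega$, where $x$ is uniform in $\Lambda\cap(C\times(C-C))$. By countable additivity, some $W_0$ is a modulus for all elements of $\Omega$ outside a set of $\mu$-measure at most $\eta$. Put $W=W_0[\Gamma_0]$, so that $W\Gamma\sub W_0\Gamma_0$.

Let $R,R'\sub\Gamma_0$ lie in one coset of $W\Gamma$, and put $w=[R]1_{\Gamma\times R}-[R']1_{\Gamma\times R'}$. By \eqref{replace}, it remains to bound $\lim V^{-2}\sum_{x\in S}H(x)w(x)$, where $S$ is the set of $(u,v)\in\Lambda$ with $v/N\in U$ and $u+p_jv\in C$ for all $j$. These conditions say that $(u/N,v/N)$ lies in a fixed bounded convex set, so a fixed translation changes $S$ by $o(V^2)$ points. Averaging over translations by $y\in[1,\ell]^{2e}$, we find for every fixed $\ell$ that the limit is
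\[ O\Big(\int D_\ell\,d\mu\Big),\qquad\text{where}\quad D_\ell(H')=\max_{x\in\Lambda}\big|\E_{y\in[1,\ell]^{2e}}H'(y)w(x+y)\big|.\]
As $w$ is periodic, this is a maximum of finitely many terms, so $D_\ell$ is continuous on $\Omega$. We have $D_\ell\le[R]+[R']$ and $\limsup_\ell D_\ell\le2[\Gamma_0]$ everywhere. If $W_0$ is a modulus for $H'$, then $D_\ell(H')\to0$, as we see by splitting the first factor $\Gamma$ into cosets of $W_0\Gamma$. Hence $\limsup_\ell\int D_\ell\,d\mu=O(\eta)$.
\end{proof}

\subsection{Riesz--Sobolev in boxes}

Let $\D_a\subset\R^2$ be the disc of area $a$ centred at the origin, and put
\[ \Phi(a,b,c)=\vol\{(x,y)\in\D_a\times\D_b:x+y\in\D_c\}=\int_{\D_c}\vol\big(\D_a\cap(\D_b+z)\big)\,dz .\]
This function is symmetric and homogeneous of degree $2$, and $\Phi(a,b,c)\le bc$. The Riesz--Sobolev inequality \cite[Theorem 3.7]{LL} states that for measurable $E_1,E_2,E_3\subset\R^2$ of areas $a,b,c$, the set of $(x,y)\in E_1\times E_2$ with $-x-y\in E_3$ has volume at most $\Phi(a,b,c)$. We transfer it to $\Z^2$ by compression, as Shao \cite{Sh} did for bounds on additive energy.

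\begin{lem}\label{riesz}
Let $L,L'\ge1$ and $X_1,X_2,X_3\sub\Z^2\cap([-L,L]\times[-L',L'])$. Then $x_1+x_2+x_3=0$ has at most $\Phi(|X_1|,|X_2|,|X_3|)+O(L^2+L'^2)$ solutions with $x_j\in X_j$.
\end{lem}

\begin{proof}
We first recall the one-dimensional bound (see \cite[Lemma 2]{LP}). Let $Y_1,Y_2,Y_3\subset\Z$ have sizes $\ell_1\le\ell_2\le\ell_3$. Deleting $\max Y_1$ from $Y_1$ and $\min Y_2$ from $Y_2$ destroys at most one zero-sum triple for each element of $Y_3$. Put $t_0=\max\{0,(\ell_1+\ell_2-\ell_3)/2\}$ and do this $t=\lfloor t_0\rfloor$ times. It follows that the number of zero-sum triples is at most
\[ t\ell_3+(\ell_1-t)(\ell_2-t)\le\ell_1\ell_2-t_0^2+\tfrac14 .\]
Here $\ell_1\ell_2-t_0^2$ is the measure of the zero-sum triples in the centred real intervals of lengths $\ell_1,\ell_2,\ell_3$.

Replace each column of each $X_j$ by the centred real interval whose length is its size. This gives subsets of $\Z\times\R$, and the measure of the zero-sum triples falls by at most $O(L^2)$. Now do the same to each row of the new sets. Integrating the one-dimensional bound over triples of rows, we lose a further $O(L'^2)$. We are left with three planar sets of areas $|X_j|$, to which the Riesz--Sobolev inequality applies.
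\end{proof}

Put $\Psi(a,c)=2\Phi(a/2,a/2,c)=\frac12\Phi(a,a,2c)$. If $t=1-\cos\theta$ with $0\le\theta\le\pi$, the formula for the area of a lens gives $\frac{d}{dt}\Psi(1,t)=1-(\theta+\sin\theta)/\pi$. Integrating, we find that $\Psi(1,t)$ is the function $\psi(t)$ from \eqref{psi}. For $t\ge2$ we put $\psi(t)=\Psi(1,t)=1/2$. Then $\psi$ is twice continuously differentiable on $(0,\infty)$, and
\begin{equation}\label{second}
\psi(0)=0,\qquad\psi'(0)=1,\qquad\psi''(t)=-\frac1\pi\sqrt{\frac{2-t}{t}}\quad(0<t\le2).
\end{equation}
Define $G(a,b)=\Psi(a,b)+\Psi(b,a)-2\gamma_0ab$ and $\delta=\gamma-\gamma_0$. As $\Psi(t,1)=t^2/2$ for $t\le1/2$, the definition of $\gamma$ says that
\begin{equation}\label{delta}
\delta=\max\{G(a,b):a+b=1,\ 0\le b\le a/4\}.
\end{equation}

\begin{lem}\label{G}
If $0\le b\le a/4$ then $G(a,b)\le ab/3$. If $a/4\le b\le a$ then $G(a,b)\le0$. In particular, $0\le3\delta\le4/25$.
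\end{lem}

\begin{proof}
Let $g(t)=G(1,t)=\psi(t)+t^2\psi(1/t)-2\gamma_0t$. For $t\le1/4$ we have $g(t)\le(1+\frac18-2\gamma_0)t\le t/3$. This proves the first assertion, and with \eqref{delta} it gives the bound on $\delta$.

On $[1/4,1/2]$ we have $g''=1+\psi''\ge1-\sqrt7/\pi>0$. On $(1/2,1)$ we have
\[ g'''(t)=\psi'''(t)-t^{-4}\psi'''(1/t)=\frac1{\pi t^{3/2}}\Big(\frac1{\sqrt{2-t}}-\frac1{\sqrt{t(2t-1)}}\Big)<0 .\]
Also $g''(1)=\frac12-\frac2\pi<0$. So for some $t_1$, the function $g$ is convex on $[1/4,t_1]$ and concave on $[t_1,1]$. As $g(1)=g'(1)=0$, we have $g\le0$ on $[t_1,1]$. Finally, \eqref{psi} gives $\psi(1/4)<0.18$, so $g(1/4)<0.18+\frac1{32}-0.215<0$. By convexity, $g\le0$ on $[1/4,t_1]$ too.
\end{proof}

Our potential function is
\[ J(a,c)=\gamma_0a^2+\Psi(a,c)+(\delta a^2-ac/3)_+ ,\]
where $x_+=\max\{x,0\}$. It is non-negative, and $J(a,0)=\gamma a^2$.

\begin{lem}\label{potential}
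For all $a,b,c\ge0$ we have $2\Phi(a,b,c)\le J(a+b,c)-J(a,b)-J(b,a)$.
\end{lem}

\begin{proof}
We may assume $a+b=1$ and $b\le a$. Put $\Delta(c)=\Psi(1,c)-2\Phi(a,b,c)$. As $\delta b^2\le ab/3$, the inequality to be proved is
\begin{equation}\label{goal}
G(a,b)+(\delta a^2-ab/3)_+\le(\delta-c/3)_++\Delta(c).
\end{equation}
For each $z$, the set $\{(x,a',b'):\pi|x|^2\le a',\ \pi|x-z|^2\le b'\}$ is convex. So by the Brunn--Minkowski inequality, $\vol(\D_{a'}\cap(\D_{b'}+z))^{1/2}$ is concave in $(a',b')$ where it is positive. It is also symmetric, so its value at $(1/2,1/2)$ is at least its value at $(a,b)$. Integrating over $z\in\D_c$, we see that $\Delta$ is non-negative and non-decreasing.

If $b\ge a/4$, then the left side of \eqref{goal} is at most $0$ by Lemma \ref{G}, and we are done. So suppose $b<a/4$. By Lemma \ref{G} and \eqref{delta}, the left side is at most $\max\{G(a,b),\delta a^2\}\le\delta$. For $c\le3\delta\le4/25$, we obtain from \eqref{second} that
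\[ \psi(c)\ge c-\frac{4\sqrt2}{3\pi}c^{3/2}\ge\Big(1-\frac23\cdot\frac25\Big)c=\frac{11}{15}c ,\]
whereas $2\Phi(a,b,c)\le2bc\le\frac25c$. Hence $\Delta(c)\ge c/3$ for $c\le3\delta$, and by monotonicity $\Delta(c)\ge\delta$ for larger $c$. In both ranges the right side of \eqref{goal} is at least $\delta$.
\end{proof}

\section{Proofs}

We prove the two structural results first, and then deduce Theorems \ref{general} and \ref{irt}.

\begin{proof}[Proof of Theorem \ref{stab}]
Fix $\epsilon>0$ with $T_\cP(A)\ge(\beta+2\epsilon)n^2$. Any three entries of a $p$-tuple satisfy a fixed linear equation with non-zero coefficients. Suppose that $A_0\sub A$ meets at least $\epsilon n^2$ of the tuples counted by $T_\cP(A)$. Then some equation $\alpha x+\alpha'y=z$ with $\alpha\alpha'\ne0$ has at least $cn^2$ solutions in $A_0\times A\times A$, where $c=c(\epsilon,\cP)>0$. By two applications of Cauchy--Schwarz, $A_0$ has at least $c^4n^3$ additive quadruples. So by applying Theorem \ref{classical}(a) repeatedly, we find a fixed number of disjoint sets $A_i\sub A$ with $A_i\sim A_i$ whose union contains all but $\epsilon n^2$ of the tuples.

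Call $(p;i_1,\dots,i_m)$ \emph{active} if $\lim T_p(A_{i_1},\dots,A_{i_m})/n^2>0$. The active types account for at least $\beta n^2$ tuples. Form a graph by joining two indices if they occur in a common active type. As $\sum_i|A_i|\le n$, some component, say $\{1,\dots,s\}$, has a set $\cT$ of active types with
\begin{equation}\label{component}
\sum_{\tau\in\cT}T_p(A_{i_1},\dots,A_{i_m})\ge\beta\Big(\sum_{i\le s}|A_i|\Big)^2 .
\end{equation}

The $p$-tuples are the solutions of $x_j=(1-p_j)x_1+p_jx_2$ for $3\le j\le m$. So for $\tau\in\cT$ and $j\ge3$, Lemma \ref{comm}(a) gives
\[ A_{i_j}\sim(1-p_j)A_{i_1}\sim p_jA_{i_2}. \]
By connectivity there are fixed $\lambda_i\in E^\times$ with $A_i\sim\lambda_iA_1$ for all $i\le s$. Let $K$ be the field generated by the numbers $(1-p_j)\lambda_{i_1}/\lambda_{i_j}$ and $p_j\lambda_{i_2}/\lambda_{i_j}$, over all $\tau\in\cT$ and $j\ge3$. Each generator $\kappa$ satisfies $\kappa A_1\sim A_1$. By Lemma \ref{comm}(b), $K$ is a number field and $\kappa A_1\sim A_1$ for every fixed $\kappa\in K^\times$. By the choice of $K$, each plane
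\[ L_\tau=\{x\in\C^m:(\lambda_{i_1}x_1,\dots,\lambda_{i_m}x_m)\text{ is a $p$-tuple}\} \]
is defined by equations over $K$.

These properties survive if we multiply the $\lambda_i$ by elements of $K^\times$. Choose a fixed $K$-linear map $\theta:\C\to K$ with $\theta(1/\lambda_i)\ne0$ for all $i$, and rescale so that $\theta(1/\lambda_i)=1$. Now $\lambda_i/\lambda_{i'}\in K$ implies $\lambda_i=\lambda_{i'}$. Moreover, $L_\tau$ contains $(1/\lambda_{i_1},\dots,1/\lambda_{i_m})$, so by applying $\theta$ we see that it contains $(1,\dots,1)$. Let $p^\tau\in K^m$ be the element of $L_\tau$ that begins with $0,1$. Its entries are distinct, since two entries determine an element of $L_\tau$. Thus $L_\tau$ is the set of $p^\tau$-tuples, which is (ii).

Finally, apply Lemma \ref{box} to $B=\bigcup_{i\le s}\lambda_i^{-1}A_i\sim A_1$, and let $X_i=C\cap\phi^{-1}(\lambda_i^{-1}A_i)$. Then (i) holds. By the injectivity in that lemma, a fixed linear equation over $K$ holds for elements of $C$ if and only if it holds for their images. So (iii) follows from \eqref{component}.
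\end{proof}

\begin{proof}[Proof of Theorem \ref{rescale}]
For $t\in\Gamma\otimes\R$, let $\Nm(t)$ be the absolute value of the determinant of multiplication by $t$. Thus $\Nm(N)=V$, and $\Nm(q)$ is the index of $q\Gamma$ whenever $q\in\Gamma$ and $\Nm(q)\ne0$. Fix a small $\xi>0$, and let $U$ be the ball of radius $\xi$ about the identity of this algebra. Apply Lemma \ref{classes} with $\eta=\xi^2\vol U$ to each of the given tuples. Let $W$ be a common multiple of the resulting integers such that all $Wp_j$ lie in $\cO$. Let $M$ be fixed and large in terms of these choices.

Choose $q$ uniformly from $\{q\in1+W\Gamma:Mq/N\in U\}$, and then choose $a$ uniformly from a set of representatives for $\Gamma/q\Gamma$. We have $\Nm(q)=(1+O(\xi))V/M^e$. Given $q$, the mean of $|X_j^*|$ is $|X_j|/\Nm(q)$, which proves the first estimate. If $qy\in C-C$ then $y/M\in[-3,3]^e$, so $|C^*|\le(3M+1)^e\le(4M)^e$.

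Consider one of the tuples, with $f$ and $\Sigma$ as in Section \ref{sec:res}. For $y\in\Gamma$ we have $p_jqy-p_jy\in\Gamma$, so $f(qy)=0$ unless all $p_jy$ lie in $\Gamma$. Summing over $a$ therefore gives
\begin{equation}\label{mean}
\E\,T_p(X_1^*,\dots,X_m^*)=\E_q\frac{V}{\Nm(q)}\sum_{y\in\Gamma}f(qy)=(1+O(\xi))M^e\sum_{y/M\in[-3,3]^e}\E_qf(qy).
\end{equation}

For $r\in\Gamma$, the measures $W^eV^{-1}\sum_{v\in r+W\Gamma}f(v)\delta_{v/N}$ have a weak limit with a density $F_r\le3^e$ supported in $[-2,2]^e$. Thus $\Sigma(r+W\Gamma,U')=\int_{U'}F_r$ for every fixed convex $U'$, and
\begin{equation}\label{total}
W^{-e}\sum_{r\in\Gamma/W\Gamma}\int F_r=\lim V^{-2}T_p(X_1,\dots,X_m).
\end{equation}
For invertible $t$, let $\tilde F_r(t)$ be the mean of $F_r$ on $tU$. For other $t$, put $\tilde F_r(t)=0$. This function is bounded by $3^e$, supported in $[-3,3]^e$, and continuous outside the closed null set $\{\Nm=0\}$. So it is Riemann integrable, and by Fubini's theorem $\int\tilde F_r=(1+O(\xi))\int F_r$.

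Suppose that $y\in\Gamma$ and $t=y/M$ has $\Nm(t)>\xi$. Then $qy$ is uniformly distributed on the set of $v\in y+Wy\Gamma$ with $v/N\in tU$. The class $y+Wy\Gamma$ lies inside $y+W\Gamma$, and $\vol(tU)\ge\xi\vol U$. So Lemma \ref{classes} gives
\[ \lim\E_qf(qy)=\frac{\Sigma(y+Wy\Gamma,tU)}{\vol(tU)}=\frac{\Sigma(y+W\Gamma,tU)}{\vol(tU)}+O(\xi)=\tilde F_y(y/M)+O(\xi).\]
For large $M$, the number of remaining $y$ in \eqref{mean} is at most $\xi'M^e$, where
\[ \xi'=\xi+\vol\{t\in[-3,3]^e:\Nm(t)\le\xi\}. \]
Hence
\[ \lim M^{-2e}\,\E\,T_p(X_1^*,\dots,X_m^*)=M^{-e}\sum_{y\in\Gamma}\tilde F_y(y/M)+O(\xi').\]
As $M\to\infty$, the first term on the right tends to $W^{-e}\sum_r\int\tilde F_r$, which is within $O(\xi)$ of \eqref{total}. The implied constants do not depend on $\xi$, $W$ or $M$, and $\xi'\to0$ as $\xi\to0$. This proves the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
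Let $t(n)$ be the maximum in the statement, and fix $\beta>0$ smaller than the ordinary upper limit of $t(n)/n^2$. (If there is no such $\beta$, the sequence tends to $0$.) We show that the ordinary lower limit is at least $\beta$. Choose the ultrafilter so that $\lim t(n)/n^2>\beta$, and apply Theorem \ref{stab} to extremal sets.

Order the sides of $C$ so that the first $d$ tend to infinity and the others are fixed. Then $d\ge1$, and $C=C'\times C''$ with $C'\subset\Gamma=\cO^d$ and $C''$ fixed. For $z\in C''$ let $X_{i,z}=\{x\in C':(x,z)\in X_i\}$. Then
\[ T_{p^\tau}(X_{i_1},\dots,X_{i_m})=\sum T_{p^\tau}(X_{i_1,z_1},\dots,X_{i_m,z_m}),\]
where the sum is over the $p^\tau$-tuples $(z_1,\dots,z_m)$ in $C''$. Apply Theorem \ref{rescale} in $C'$ to all the tuples that occur here, and also to the pattern $(0,1)$ with every pair of sets $X_{i,z}$. Note that $T_{(0,1)}(X,X')=|X||X'|$. Put
\[ Y_i=\bigcup_{z\in C''}X_{i,z}^*\times\{z\},\qquad Z=M^{-e}\sum_i|Y_i|,\qquad T=M^{-2e}\sum_{\tau\in\cT}T_{p^\tau}(Y_{i_1},\dots,Y_{i_m}).\]
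With $\sigma=\lim V^{-1}\sum_i|X_i|\in(0,\infty)$, and with implied constants independent of $\epsilon$ and $M$, we obtain
\[ \E Z=\sigma+O(\epsilon),\qquad\E Z^2=\sigma^2+O(\epsilon),\qquad\E T\ge\beta\sigma^2-O(\epsilon),\qquad T=O(1).\]
By Chebyshev's inequality, $Z>\sigma+\epsilon^{1/3}$ has probability $O(\epsilon^{1/3})$. So for every sufficiently large $M$ there are a value of $n$ and an outcome with $Z\le\sigma+\epsilon^{1/3}$ and $T\ge\beta\sigma^2-O(\epsilon^{1/3})$.

To return to the plane, choose $w_1,\dots,w_k\in\C$ linearly independent over $E$, and put $\phi'(r)=\sum r_jw_j$. We claim that the sets $\lambda_i\phi'(Y_i\setminus\{0\})$ are disjoint. Indeed, if $\lambda_i\phi'(r)=\lambda_{i'}\phi'(r')$ with non-zero $r\in Y_i$ and $r'\in Y_{i'}$, then $\lambda_ir=\lambda_{i'}r'$. By (i) this gives $\lambda_i=\lambda_{i'}$ and $r=r'$. Thus $X_i$ meets $X_{i'}$, so $i=i'$ by (i) again.

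Let $A'$ be the union of these sets. Removing $0$ from the $Y_i$ destroys $O(M^e)$ tuples, so by (ii)
\[ |A'|\le(\sigma+\epsilon^{1/3})M^e,\qquad T_\cP(A')\ge\big(\beta\sigma^2-O(\epsilon^{1/3})\big)M^{2e}-O(M^e).\]
Such a set exists for every large $M$. As $t(\cdot)$ is non-decreasing and $(M+1)^e/M^e\to1$, the lower limit of $t(n)/n^2$ is at least $\beta-O(\epsilon^{1/3})$. Now let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irt}]
Let $p=(0,1,\ii)$ and $\varpi=1-\ii$. The $p$-tuples are the solutions of
\begin{equation}\label{eqn}
x_3=\varpi x_1+\ii x_2 ,
\end{equation}
and $T_p(A)-|A|$ is the number of isosceles right triangles in $A$.

We first check the construction of \cite{AFR}. The two colours of the chessboard are the residue classes of $\Z[\ii]$ modulo $\varpi$. For any $x_1,x_2\in\Z[\ii]$, the point $x_3$ in \eqref{eqn} has the colour of $x_2$. Suppose that we take $c$ points of the colour of $x_1$ and $a$ points of the colour of $x_2$, in discs about $0$. Up to $o(n^2)$, the number of triangles with these colours is
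\[ \vol\{(x_1,x_2)\in\D_c\times\D_a:\varpi x_1+\ii x_2\in\D_a\}=\tfrac12\Phi(2c,a,a)=\Psi(a,c).\]
With $a\approx n/(1+t)$ black points and $b=n-a$ white points, the total is $\gamma_0(a^2+b^2)+\Psi(a,b)+\Psi(b,a)+o(n^2)$. For the best $t$ this is $(\gamma+o(1))n^2$.

Suppose that the upper bound fails. Then for a suitable ultrafilter we can apply Theorem \ref{stab} with $\cP=\{p\}$ and some fixed $\beta>\gamma$. Here $E=\Q(\ii)$, so $K$ is $\Q$ or $\Q(\ii)$.

Suppose $K=\Q$. Comparing coefficients in (ii) gives $\lambda_{i_3}\in\varpi\lambda_{i_1}\Q^\times$ for each $\tau\in\cT$. For $\lambda\in\C^\times/\Q^\times$, let $n_\lambda$ be the total size of the $X_i$ with $\lambda_i\in\lambda$. By (i), the tuples counted in (iii) correspond to distinct $p$-tuples in $A$, each determined by its first and third entries. So there are at most $\sum_\lambda n_\lambda n_{\varpi\lambda}$ of them. As $\varpi$ has order $4$ in $\C^\times/\Q^\times$, each orbit contributes $(n_\lambda+n_{\varpi^2\lambda})(n_{\varpi\lambda}+n_{\varpi^3\lambda})$ to this sum. Hence the sum is at most $\frac14(\sum_i|X_i|)^2$, which contradicts $\beta>1/4$.

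Thus $K=\Q(\ii)$, and we use the integral basis $1,\ii$. All the $\lambda_i$ are equal and every $p^\tau$ is $p$. So $X=\bigcup_iX_i\sub C\subset\Z[\ii]^k$ has $|X|=\Theta(n)$ and $T_p(X)\ge\beta|X|^2$. We may assume that $N_1\to\infty$.

We claim that any $Y_1,Y_2,Y_3\sub X$ satisfy
\begin{equation}\label{local}
T_p(Y_1,Y_2,Y_3)\le\Phi(|Y_1|,|Y_2|,|Y_3|)+o(n^2).
\end{equation}
The left side counts zero-sum triples in $\varpi Y_1$, $\ii Y_2$ and $-Y_3$. Map $\Z[\ii]^k=\Z^{2k}$ homomorphically to $\Z^2$ by keeping the first real coordinate and reading the other $2k-1$ as digits in a mixed base. We can do this injectively on the three sets, with images in a rectangle of sides $O(N_1)$ and $O(n/N_1)$. As $N_1^2=O(n)$ and $N_1\to\infty$, both sides are $o(n)$. So \eqref{local} follows from Lemma \ref{riesz}.

The residue classes of $\Z[\ii]$ modulo $\varpi^j$ form level $j$ of a binary tree. For a node $R$ other than the root, let $R0$ and $R1$ be its children and $\bar R$ its sibling. Let $a_R$ be the number of points of $X$ whose first coordinate lies in $R$.

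Fix $h\in\mathbb N$. Consider a $p$-tuple $(x_1,x_2,x_3)=(u,u+v,u+\ii v)$ in $X$, and let $j$ be the $\varpi$-adic valuation of the first coordinate of $v$. As $v\in C-C$ and $N_1\to\infty$, there are $O(2^{-h}n^2)$ tuples with $j\ge h$, where the constant does not depend on $h$. Suppose $j<h$. As $x_2-x_3=\varpi v$, the first coordinates of $x_2$ and $x_3$ lie in different children of a node $R$ at level $j+1$, and that of $x_1$ lies in $\bar R$. There are two ways to assign the children, so \eqref{local} gives
\[ T_p(X)\le\sum_R2\Phi(a_{R0},a_{R1},a_{\bar R})+O(2^{-h}n^2)+o(n^2),\]
where $R$ runs over levels $1,\dots,h$. By Lemma \ref{potential}, the term for $R$ is at most
\[ J(a_R,a_{\bar R})-J(a_{R0},a_{R1})-J(a_{R1},a_{R0}).\]
These bounds telescope. As $J\ge0$, their sum is at most $J(a,b)+J(b,a)$, where $a$ and $b$ are the two values of $a_R$ at level $1$. By Lemma \ref{potential} with $c=0$, this is at most $J(|X|,0)=\gamma|X|^2$. Taking $h$ large gives $\beta\le\gamma$, a contradiction.
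\end{proof}

\section{Concluding remarks}

Our proof of Theorem \ref{limit} gives no rate of convergence, and so no procedure for approximating $c_Q$ to a given accuracy. The calculation in Theorem \ref{irt} relies on two features of \eqref{eqn}: its field has a single infinite place, and its only non-unit coefficient is a prime of norm $2$. Other triangles involve several primes or fields of higher degree. For sets of four or more points we do not know whether the nilsequences of Section \ref{sec:res} can give better configurations than residue classes do.

\begin{quest}
Is $c_Q$ computable for every $Q$ with algebraic coordinates? Which triangle has the largest value of $c_Q$?
\end{quest}

\begin{thebibliography}{RSXZZ26}

\bibitem[Aar19]{Aa} J. Aaronson, Maximising the number of solutions to a linear equation in a set of integers, \emph{Bull. Lond. Math. Soc.} 51 (2019), 577--594.

\bibitem[AEF04]{AEF} B. M. \'Abrego, G. Elekes and S. Fern\'andez-Merchant, Structural results for planar sets with many similar subsets, \emph{Combinatorica} 24 (2004), 541--554.

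\bibitem[AF00]{AF} B. M. \'Abrego and S. Fern\'andez-Merchant, On the maximum number of equilateral triangles, I, \emph{Discrete Comput. Geom.} 23 (2000), 129--135.

\bibitem[AFKK16]{AFKK} B. M. \'Abrego, S. Fern\'andez-Merchant, D. J. Katz and L. Kolesnikov, On the number of similar instances of a pattern in a finite set, \emph{Electron. J. Combin.} 23 (2016), Paper 4.39.

\bibitem[AFR11]{AFR} B. M. \'Abrego, S. Fern\'andez-Merchant and D. B. Roberts, On the maximum number of isosceles right triangles in a finite point set, \emph{Involve} 4 (2011), 27--42.

\bibitem[BMP05]{BMP} P. Brass, W. Moser and J. Pach, \emph{Research Problems in Discrete Geometry}, Springer, 2005.

\bibitem[CS14]{CS} P. Candela and O. Sisask, Convergence results for systems of linear forms on cyclic groups, and periodic nilsequences, \emph{SIAM J. Discrete Math.} 28 (2014), 786--810.

\bibitem[CL22]{CL1} D. Conlon and J. Lim, Sums of transcendental dilates, arXiv:2212.10128.

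\bibitem[CL25]{CL2} D. Conlon and J. Lim, Sums of algebraic dilates, arXiv:2508.18586.

\bibitem[Cro08]{Cr} E. Croot, The minimal number of three-term arithmetic progressions modulo a prime converges to a limit, \emph{Canad. Math. Bull.} 51 (2008), 47--56.

\bibitem[EE94]{EE} G. Elekes and P. Erd\H{o}s, Similar configurations and pseudo grids, in \emph{Intuitive Geometry (Szeged, 1991)}, North-Holland, 1994, 85--104.

\bibitem[EP76]{EP} P. Erd\H{o}s and G. Purdy, Some extremal problems in geometry IV, \emph{Congr. Numer.} 17 (1976), 307--322.

\bibitem[GS08]{GS} B. Green and O. Sisask, On the maximal number of 3-term arithmetic progressions in subsets of $\Z/p\Z$, \emph{Bull. Lond. Math. Soc.} 40 (2008), 945--955.

\bibitem[GTZ12]{GTZ} B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers $U^{s+1}[N]$-norm, \emph{Ann. of Math.} 176 (2012), 1231--1372.

\bibitem[HKT23]{HKT} P. van Hintum, P. Keevash and M. Tiba, On Ruzsa's discrete Brunn--Minkowski conjecture, arXiv preprint, 2023.

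\bibitem[K\L06]{KL} S. Konyagin and I. \L aba, Distance sets of well-distributed planar sets for polygonal norms, \emph{Israel J. Math.} 152 (2006), 157--179.

\bibitem[Kor26]{Ko} S. Korsky, Affine copies of three-point patterns in sets of integers, arXiv:2609.02308.

\bibitem[Kur21]{Ku} S. Kurz, Plane point sets with many squares or isosceles right triangles, arXiv:2112.12716.

\bibitem[LR97]{LR} M. Laczkovich and I. Z. Ruzsa, The number of homothetic subsets, in \emph{The Mathematics of Paul Erd\H{o}s II}, Springer, 1997, 294--302.

\bibitem[Lei05]{Le} A. Leibman, Pointwise convergence of ergodic averages for polynomial actions of $\Z^d$ by translations on a nilmanifold, \emph{Ergodic Theory Dynam. Systems} 25 (2005), 215--225.

\bibitem[LP14]{LP} V. F. Lev and R. Pinchasi, Solving $a\pm b=2c$ in elements of finite sets, \emph{Acta Arith.} 163 (2014), 127--140.

\bibitem[LL01]{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

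\bibitem[RSXZZ26]{RSXZZ} \v{Z}. Ran\dj elovi\'c, X. Shao, M. W. Xu, S. Zhang and Y. Zhou, Maximising the number of solutions to linear equations, arXiv:2609.06975.

\bibitem[Sha13]{Sh} X. Shao, Large values of the additive energy in $\R^d$ and $\Z^d$, arXiv:1308.2247.

\bibitem[TV06]{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
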